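\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ez}{\mathcal{E}_0}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\avg}[1]{\langle #1\rangle}

\begin{document}
\title[Liouville type problems for the complex Monge--Amp\`ere operator]{Liouville type problems for the complex Monge--Amp\`ere operator and sharp Moser--Trudinger inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every bounded solution of $(dd^cu)^n=\lambda e^{-u}dV$ in the unit ball of $\C^n$ with zero boundary values is radial, as conjectured by Berman and Berndtsson. The proof follows Weinberger's $P$-function method. We deduce the sharp Moser--Trudinger and Brezis--Merle inequalities for plurisubharmonic functions, with no symmetry assumption.
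\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Gidas, Ni and Nirenberg \cite{GNN} reads as follows: \textit{if $B$ is a Euclidean ball, $f\in C^1$ and $u\in C^2(\overline B)$ is a positive solution of $\Delta u+f(u)=0$ vanishing on $\partial B$, then $u$ is radial.} In the disc, with $f(u)=\lambda e^u$, it yields all the solutions of Liouville's equation, which are the extremals of a sharp inequality of Moser--Trudinger type. The proof moves planes, and so it needs the equation to be invariant under reflections.

Weinberger \cite{We} found a way to symmetry that uses no reflections. One shows that an auxiliary function, the $P$-function, is subharmonic. A Pohozaev identity then forces it to be harmonic, and the resulting condition on the Hessian is integrated as in Obata's theorem. Farina and Roncoroni \cite{FR} carried out these three steps for Serrin's problem in warped products with Ricci curvature bounded from below.

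Here we apply the same scheme to a K\"ahler--Einstein metric which is itself the unknown. Let $B$ be the unit ball of $\C^n$ and $S=\partial B$. We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $dV=(dd^c|z|^2)^n$. Thus $V$ is the Lebesgue measure normalized by $V(B)=1$, and $(dd^cu)^n=\det(u_{i\bar j})\,dV$ for smooth $u$. For $\lambda>0$ we consider the problem
\begin{equation}\label{pb}
\begin{cases}
(dd^cu)^n=\lambda e^{-u}\,dV &\mbox{in } B,\\
u=0 &\mbox{on } S,
\end{cases}
\end{equation}
where $u$ is plurisubharmonic (psh). Prescribing the total mass $a>0$ instead of $\lambda$ gives the mean field equation
\begin{equation}\label{mf}
(dd^cu)^n=a\,\frac{e^{-u}\,dV}{\int_B e^{-u}\,dV}\quad\text{in }B,\qquad u=0\quad\text{on }S.
\end{equation}
For $t\in(0,1)$, the Fubini--Study potential
\begin{equation}\label{ut}
u_t(z)=(n+1)\log\big(1-t+t|z|^2\big)
\end{equation}
solves these problems with $\lambda=(n+1)^nt^n(1-t)$ and $a=(n+1)^nt^n$.

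If $n\geq2$, reflections in real hyperplanes preserve neither the operator nor plurisubharmonicity, so planes cannot be moved. Solutions in pseudoconvex domains were constructed by Berman and Berndtsson \cite{BB1}, by Cegrell \cite{Ce3} and by Guedj, Kolev and Yeganefar \cite{GKY}. Berman and Berndtsson conjectured that in the ball the functions \eqref{ut} are the only ones. To our knowledge, uniqueness has been obtained only under additional assumptions on the solution, such as invariance under the circle action $z\mapsto e^{i\vartheta}z$ (see \cite{BB1,GKY}), and, by Lu and Phung \cite{LP}, for small $a$. Our first theorem proves the conjecture.

\begin{theorem}\label{main}
Let $n\geq1$ and $\lambda>0$. Let $u$ be a bounded psh function in $B$ which tends to zero at $S$ and solves \eqref{pb} in the sense of Bedford and Taylor. Then $u=u_t$ for some $t\in(0,1)$ with $\lambda=(n+1)^nt^n(1-t)$.

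In particular, \eqref{mf} has exactly one such solution if $0<a<(n+1)^n$, and none if $a\geq(n+1)^n$.
\end{theorem}

Problem \eqref{pb} is the Euler--Lagrange equation of the Moser--Trudinger inequality for psh functions. We recall the setting.

\begin{definition}
A bounded domain $\Omega\subset\C^n$ is hyperconvex if it carries a negative continuous psh function tending to zero at $\partial\Omega$. The class $\Ez(\Omega)$ consists of the bounded psh functions $u$ which tend to zero at $\partial\Omega$ and have $\int_\Omega(dd^cu)^n<\infty$. The energy of $u$ is
$$
E(u)=\int_\Omega(-u)(dd^cu)^n .
$$
\end{definition}

It was proved in \cite{BB1}, and by another method in \cite{Ce3}, that for every $\delta>0$
\begin{equation}\label{quasi}
\log\int_\Omega e^{-u}\,dV\leq\frac{1+\delta}{(n+1)^{n+1}}\,E(u)+C_\delta\qquad\text{for all }u\in\Ez(\Omega).
\end{equation}
See \cite{WWZ} for an approach by a gradient flow. The inequality fails for $\delta<0$. The sharp case $\delta=0$ was established in \cite{BB1,BB2} for circle invariant functions in the ball, and was left open in general. Our second theorem settles it and identifies the extremals. After a dilation we may assume $\Omega\subset B$. We write
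$$
\gamma_n=1+\frac12+\dots+\frac1n .
$$

\begin{theorem}\label{onofri}
Let $\Omega\subset B$ be hyperconvex, let $u\in\Ez(\Omega)$, $u\not\equiv0$, and define $t\in(0,1)$ by
\begin{equation}\label{deft}
E(u)=(n+1)^{n+1}\int_0^t\frac{s^n}{1-s}\,ds .
\end{equation}
Then
\begin{equation}\label{micro}
\int_\Omega(e^{-u}-1)\,dV\leq\frac{t}{1-t}\,,
\end{equation}
and for $\Omega=B$ equality holds if and only if $u=u_t$. In particular
\begin{equation}\label{MT}
\log\int_\Omega e^{-u}\,dV<\frac{E(u)}{(n+1)^{n+1}}+\gamma_n ,
\end{equation}
and for $\Omega=B$ neither of the two constants can be lowered.
\end{theorem}

The last theorem contains the endpoint forms of the inequalities of Moser and of Brezis--Merle.

\begin{theorem}\label{moser}
Let $\Omega\subset B$ be hyperconvex and $u\in\Ez(\Omega)$.
\begin{itemize}
\item[(i)] If $E(u)\leq1$, then
$$
\int_\Omega\exp\big(n|u|^{\frac{n+1}{n}}\big)\,dV\leq C_n ,
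$$
where $C_n$ depends only on $n$.
\item[(ii)] If $\int_\Omega(dd^cu)^n\leq m^n$ with $m>0$, then $V(\{u<-s\})\leq e^{\gamma_n}e^{-ns/m}$ for all $s>0$. If moreover $m<1$, then
$$
\int_\Omega e^{-nu}\,dV\leq1+e^{\gamma_n}\frac{m}{1-m}\,.
$$
\end{itemize}
\end{theorem}

We add some comments. For $n=1$ the three theorems are classical. For $n\ge2$, (i) was known with $n$ replaced by any smaller number \cite{BB1}, and as stated for circle invariant functions in the ball \cite{BB2}. The volume estimate in (ii) was proved by \AA hag, Cegrell, Ko\l odziej, Pham and Zeriahi \cite{ACKPZ}, in their solution of a conjecture of Demailly, with an additional factor $(1+s/m)^{n-1}$. Multiples of $\max(\log|z|^2,-s)$ show that the exponents in (i) and (ii), and the rate $(1-m)^{-1}$, are optimal. Theorem \ref{main} concerns the ball only, and we make no claim on uniqueness in other domains.

Everything rests on the $P$-function
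\begin{equation}\label{P}
P=e^{-w}\big(1+|\partial w|_g^2\big),\qquad\text{where } w=\frac{u}{n+1}\ \text{ and }\ g_{i\bar j}=w_{i\bar j}.
\end{equation}
Its subharmonicity is a Bochner computation of the kind used by Obata \cite{Ob}. A related function appears in the work of S.-Y. Li \cite{SYL} on complete K\"ahler--Einstein metrics of negative curvature, and \cite{CFP} treats the real Liouville equation with a $P$-function. Unlike in \cite{We,FR}, no second boundary condition is available, so $P$ is not known to be constant on $S$. The new point is that $(P-1)^{1/(n+1)}$ is still subharmonic, and that for exactly this power the Pohozaev identity makes the flux through $S$ nonpositive.

\medskip

\noindent{\bf Organization of the paper.} Section \ref{prelim} contains the Obata-type lemma, the Pohozaev-type identity and the facts we borrow from pluripotential theory. The theorems are proved in Section \ref{proofs}. Appendix \ref{app} shows that bounded solutions of \eqref{pb} are smooth up to the boundary.

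\section{Preliminaries}\label{prelim}

In Subsections \ref{sub_obata} and \ref{sub_poho}, $w\in C^\infty(\overline B)$ is strictly psh on $\overline B$ and solves
\begin{equation}\label{eqw}
\det(w_{i\bar j})=\mu e^{-(n+1)w}\quad\text{in }B,\qquad w=0\quad\text{on }S .
\end{equation}
This is \eqref{pb} for $u=(n+1)w$ and $\lambda=(n+1)^n\mu$. Subscripts on functions are partial derivatives, and repeated indices are summed. We put
$$
g_{i\bar j}=w_{i\bar j},\quad L=g^{i\bar j}\partial_i\partial_{\bar j},\quad \xi=g^{i\bar j}w_{\bar j}\,\partial_i,\quad Q=\xi w=|\partial w|_g^2,\quad R=z_i\partial_i .
$$
The cofactor matrix $C^{i\bar j}=(\det g)g^{i\bar j}$ satisfies $\partial_iC^{i\bar j}=\partial_{\bar j}C^{i\bar j}=0$. For fields of type $(1,0)$ we write $g(X,W)=g_{i\bar j}X^i\overline{W^j}$, while $X\cdot\overline W$, $|X|$ and $\dive X=\partial_iX^i$ are Euclidean. If $\avg{\cdot}$ denotes the mean value over $S$, the divergence theorem reads
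$$
\int_B\dive X\,dV=n\avg{X^i\bar z_i}.
$$

Let $\psi=Rw|_S$. Near $S$ we have $w=(|z|^2-1)\Psi$ with $\Psi$ real, smooth and equal to $\psi$ on $S$. By Hopf's lemma $\psi>0$. We call a $(1,0)$ vector $W$ \emph{horizontal} if $W^i\bar z_i=0$. On $S$, for horizontal $W$ and $W'$,
\begin{equation}\label{bd1}
w_i=\psi\bar z_i,\qquad g(W,W')=\psi\,W\cdot\overline{W'},\qquad g(R,W)=\overline W\psi .
\end{equation}
The second formula gives $C^{i\bar j}\bar z_iz_j=\psi^{n-1}$. Since $\det g=\mu$ on $S$, it follows that
\begin{equation}\label{bd2}
\mu Q=\psi^{n+1}\quad\text{on }S .
\end{equation}
Near $S$ we can therefore write
$$
Z:=\xi/Q=\alpha R+Y,\qquad Y\text{ horizontal}.
$$
Note that $Zw=1$ and $g(Z,Z)=1/Q$. On $S$ we get $\alpha=1/\psi$, and $g(Z,W)=\overline{Ww}/Q=0$ for horizontal $W$. By \eqref{bd1} this means that
\begin{equation}\label{bd3}
\overline W\psi=-\psi^2\,Y\cdot\overline W,\qquad\text{and in particular}\qquad Y\psi=\overline Y\psi=-\psi^2|Y|^2 .
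\end{equation}

\subsection{An Obata-type lemma}\label{sub_obata}

Let $\nabla$ be the Levi-Civita connection of $g$, and set
$$
A_{ij}=\nabla_i\nabla_jw-w_iw_j,\qquad \Phi=(P-1)^{\frac1{n+1}} .
$$
We have $P=e^{-w}(1+Q)>1$ on $\overline B$, because $w<0$ in $B$ and $Q>0$ on $S$. Hence $\Phi$ is smooth on $\overline B$.

\begin{lemma}\label{sub}
We have $LP=e^{-w}|A|_g^2$ and
$$
L\Phi\geq\frac{1}{(n+1)^2}\,(P-1)^{-\frac n{n+1}}\,e^{-w}|A|_g^2\geq0 .
$$
\end{lemma}

\begin{proof}
Since $w_{i\bar j}=g_{i\bar j}$, we have $Q_i=(\nabla_i\nabla_jw)\xi^j+w_i=A_{ij}\xi^j+(1+Q)w_i$. Therefore
\begin{equation}\label{gradP}
P_i=A_{ij}\,e^{-w}\xi^j .
\end{equation}
By \eqref{eqw} the Ricci tensor of $g$ is $-\partial_i\partial_{\bar j}\log\det g=(n+1)g_{i\bar j}$. As $Lw=n$ is constant, the Ricci identity gives
$$
g^{i\bar k}\nabla_{\bar k}\nabla_i\nabla_jw=(n+1)w_j .
$$
Also $g^{i\bar k}\nabla_{\bar k}(w_iw_j)=nw_j+w_j$, so that $g^{i\bar k}\nabla_{\bar k}A_{ij}=0$. Finally,
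\begin{equation}\label{hol}
\partial_{\bar k}\big(e^{-w}\xi^j\big)=e^{-w}g^{j\bar l}\,\overline{A_{kl}} .
\end{equation}
Applying $g^{i\bar k}\nabla_{\bar k}$ to \eqref{gradP} we obtain $LP=e^{-w}|A|_g^2$.

By \eqref{gradP}, the Cauchy--Schwarz inequality and $w\leq0$,
$$
|\partial P|_g^2\leq e^{-2w}|A|_g^2\,Q=(P-e^{-w})\,LP\leq(P-1)\,LP .
$$
It remains to insert this into
$$
L\Phi=\frac{(P-1)^{-\frac n{n+1}}}{n+1}\Big(LP-\frac n{n+1}\,\frac{|\partial P|_g^2}{P-1}\Big). \qedhere
$$
\end{proof}

The equality case determines the solution.

\begin{lemma}\label{obata}
If $A\equiv0$, then $w=\log(1-t+t|z|^2)$ for some $t\in(0,1)$.
\end{lemma}

\begin{proof}
By \eqref{gradP}, $P$ is a constant larger than $1$. Thus $Q$ is constant on $S$, and so is $\psi$ by \eqref{bd2}. Then \eqref{bd3} gives $Y=0$ on $S$, that is, $\xi=cR$ on $S$ for a constant $c>0$. By \eqref{hol} the field $e^{-w}\xi$ is holomorphic, so it equals $cR$ in all of $B$. Consequently
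$$
P=e^{-w}+e^{-w}\xi w=e^{-w}+c\,Rw .
$$
This shows that $Rw$ is real, so $Rw=\frac12r\partial_rw$ with $r=|z|$. Along each ray, $v=e^w$ solves $\frac c2r\partial_rv=Pv-1$ with $v=1$ at $r=1$. Hence $v=1-t+tr^{2P/c}$, where $t=1-1/P$. Since $w$ is smooth and strictly psh at the origin, $2P/c=2$.
\end{proof}

\subsection{A Pohozaev-type identity}\label{sub_poho}

The first identity belongs to a known family (see \cite{CL} for complex Hessian equations). We include the short proof.

\begin{lemma}\label{poho}
We have $\avg{\psi^n-\psi^{n+1}}=\mu$.
\end{lemma}

\begin{proof}
Integrating $n\det g=\partial_i(C^{i\bar j}w_{\bar j})$ we get
\begin{equation}\label{mass}
\int_B\det g\,dV=\avg{\psi^n}.
\end{equation}
The function $h=Rw$ satisfies $C^{i\bar j}h_{i\bar j}=n\det g+R(\det g)=\dive\big((\det g)R\big)$. We multiply by $w$ and integrate by parts on both sides:
$$
-n\avg{\psi^{n+1}}+n\int_Bh\det g\,dV=-\int_BC^{i\bar j}w_{\bar j}h_i\,dV=-\int_Bh\det g\,dV .
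$$
By \eqref{eqw}, $(n+1)h\det g=-R(\det g-\mu)$, and $\det g-\mu$ vanishes on $S$. Hence
$$
n\avg{\psi^{n+1}}=(n+1)\int_Bh\det g\,dV=n\int_B(\det g-\mu)\,dV ,
$$
and we conclude by \eqref{mass}.
\end{proof}

Next we compute the conormal derivative of $P$ in terms of $\psi$.

\begin{lemma}\label{conormal}
On $S$ we have
$$
\mu\re ZP=n\big(\mu+\psi^{n+1}-\psi^n\big)-\psi^{n+1}\re\dive Y .
$$
\end{lemma}

\begin{proof}
Near $S$ we have $\dive\big((\det g)QZ\big)=\partial_i(C^{i\bar j}w_{\bar j})=n\det g$ and $Z\log\det g=-(n+1)$. Therefore $ZQ=n+(n+1)Q-Q\dive Z$. On $S$ this gives
\begin{equation}\label{ZP}
ZP=ZQ-(1+Q)=n-1+nQ-Q\dive Z ,
\end{equation}
where
\begin{equation}\label{divZ}
\dive Z=n/\psi+R\alpha+\dive Y .
\end{equation}

We claim that $\re R\alpha=-1/Q$ on $S$. With $h=Rw$ we have $1=Zw=\alpha h+Yw$ near $S$. The field $[R,Y]$ annihilates $|z|^2$, so it is tangent to $S$. Hence $R(Yw)=Yh+[R,Y]w=Y\psi$ on $S$. Applying $R$ to $1=\alpha h+Yw$ we find
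\begin{equation}\label{Ralpha}
\psi\,R\alpha+\psi^{-1}Rh+Y\psi=0\quad\text{on }S.
\end{equation}
Now $R-\overline R$ is $i$ times a real field tangent to $S$, and $h$ is real on $S$. So $\re Rh=\re\overline Rh=g(R,R)$. Since $R=\psi(Z-Y)$ and $g(Z,Y)=0$, \eqref{bd1} gives
$$
g(R,R)=\psi^2\big(1/Q+\psi|Y|^2\big).
$$
By \eqref{bd3} the terms containing $|Y|^2$ cancel in the real part of \eqref{Ralpha}, and the claim follows.

From \eqref{ZP} and \eqref{divZ} we now obtain $\re ZP=n(1+Q-Q/\psi)-Q\re\dive Y$. We multiply by $\mu$ and use \eqref{bd2}.
\end{proof}

The two lemmas combine into the identity we need.

\begin{proposition}\label{identity}
We have
$$
\int_B(L\Phi)\det g\,dV+n\mu^{-\frac1{n+1}}\avg{\psi^{n+2}|Y|^2}=0 .
$$
\end{proposition}

\begin{proof}
On $S$, by \eqref{bd1} and \eqref{bd2}, we have $C^{i\bar j}z_j=\mu\xi^i/\psi=\psi^nZ^i$ and $P-1=Q=\psi^{n+1}/\mu$. Hence
$$
\int_B(L\Phi)\det g\,dV=\int_B\partial_{\bar j}(C^{i\bar j}\Phi_i)\,dV=n\avg{\psi^nZ\Phi}=\frac{n}{n+1}\,\mu^{\frac n{n+1}}\avg{ZP}.
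$$
The weight $\psi^n$ has disappeared, which is the reason for the exponent in $\Phi$. The left-hand side is real. By Lemmas \ref{poho} and \ref{conormal},
$$
\mu\avg{\re ZP}=-\re\avg{\psi^{n+1}\dive Y}.
$$
The field $Y$ is tangent to all spheres close to $S$ and centred at the origin. Thus $\avg{\dive(\phi Y)}=0$ for every smooth $\phi$. By \eqref{bd3},
$$
-\avg{\psi^{n+1}\dive Y}=(n+1)\avg{\psi^nY\psi}=-(n+1)\avg{\psi^{n+2}|Y|^2}. \qedhere
$$
\end{proof}

\subsection{Some facts from pluripotential theory}

Let $\Omega$ be hyperconvex. Besides the comparison principle \cite{BT} and \eqref{quasi}, we use the following results.

\begin{itemize}
\item[(a)] For $0\leq f\in L^2(\Omega)$ there is a unique $U_\Omega[f]\in\Ez(\Omega)$ with $(dd^cU_\Omega[f])^n=f\,dV$. It is continuous on $\overline\Omega$, and $\|U_\Omega[f]-U_\Omega[f']\|_\infty\leq C\|f-f'\|_{L^2}^{1/n}$ \cite{CP,Bl}. We write $U=U_B$. If $f$ is smooth and positive on $\overline B$, then $U[f]$ is smooth and strictly psh on $\overline B$ \cite{CKNS}.
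\item[(b)] For $u,v\in\Ez(\Omega)$ we have $\int_\Omega(-u)(dd^cv)^n\leq E(u)^{\frac1{n+1}}E(v)^{\frac n{n+1}}$ \cite{Ce1,Pe}.
\item[(c)] If $u\in\Ez(\Omega)$ and $v$ is psh with $u\leq v\leq0$, then $v\in\Ez(\Omega)$, and the mass and energy of $v$ do not exceed those of $u$. Every $u\in\Ez(\Omega)$ is a decreasing limit of functions in $\Ez(\Omega)\cap C(\overline\Omega)$ \cite{Ce1,Ce2}.
\item[(d)] If $F\in C(\overline\Omega)$ and $\Pi(F)$ is its largest psh minorant, then $(dd^c\Pi(F))^n$ is carried by $\{\Pi(F)=F\}$. If $v\leq v'$ are bounded psh functions on an open set, then $(dd^cv)^n\leq(dd^cv')^n$ on $\{v=v'\}$ (see \cite{BT,GZ}).
\end{itemize}

\section{Proof of Theorems \ref{main}, \ref{onofri} and \ref{moser}}\label{proofs}

If $u=\phi(|z|^2)$ is smooth and psh, the Monge--Amp\`ere mass of $\{|z|^2<s\}$ is $(s\phi'(s))^n$. If also $\phi(1)=0$, then $E(u)=\int_0^1(s\phi')^n\phi'\,ds$. For the functions \eqref{ut} we find
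\begin{equation}\label{values}
\begin{gathered}
(dd^cu_t)^n=(n+1)^nt^n(1-t)e^{-u_t}dV,\qquad\int_Be^{-u_t}\,dV=\frac1{1-t}\,,\\
E(u_t)=(n+1)^{n+1}\int_0^t\frac{\sigma^n}{1-\sigma}\,d\sigma ,
\end{gathered}
\end{equation}
where the last formula follows from the substitution $\sigma=ts/(1-t+ts)$.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{reg} in Appendix \ref{app}, $w=u/(n+1)$ is a smooth solution of \eqref{eqw}, strictly psh on $\overline B$. Lemma \ref{sub} gives $L\Phi\geq0$, while Proposition \ref{identity} gives $\int_B(L\Phi)\det g\,dV\leq0$. So $L\Phi\equiv0$, and $A\equiv0$ by Lemma \ref{sub}. Lemma \ref{obata} yields $u=u_t$. The remaining assertions follow from \eqref{values}, since the mass $(n+1)^nt^n$ of $u_t$ increases strictly from $0$ to $(n+1)^n$.
\end{proof}

For Theorem \ref{onofri} we use one step of the Ricci iteration of \cite{GKY}, normalized so as to preserve the energy. Given a hyperconvex $\Omega\subset B$ and $u\in\Ez(\Omega)$, $u\not\equiv0$, define
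$$
\hat u=c\,U[e^{-u}\mathbf 1_\Omega]\in\Ez(B),\qquad\text{with $c>0$ such that }E(\hat u)=E(u).
$$

\begin{lemma}\label{improve}
We have $\displaystyle\int_\Omega e^{-\hat u}\,dV\geq\int_\Omega e^{-u}\,dV+\frac12\int_\Omega(\hat u-u)^2\,dV$.
\end{lemma}

\begin{proof}
Let $v=U[e^{-u}\mathbf 1_\Omega]$ and $\varphi=U_\Omega[e^{-u}]$. By comparison $v\leq\varphi$ in $\Omega$. Hence $E(\varphi)=\int_\Omega(-\varphi)e^{-u}dV\leq\int_\Omega(-v)e^{-u}dV=E(v)$. By (b),
$$
\int_\Omega(-u)e^{-u}\,dV\leq E(u)^{\frac1{n+1}}E(v)^{\frac n{n+1}}=c\,E(v)=\int_\Omega(-\hat u)e^{-u}\,dV .
$$
Since $u,\hat u\leq0$, Taylor's formula gives $e^{-\hat u}\geq e^{-u}+e^{-u}(u-\hat u)+\frac12(\hat u-u)^2$. We integrate this over $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onofri}]
Fix $t\in(0,1)$ and let
$$
I=\sup\Big\{\int_Be^{-v}\,dV\ :\ v\in\Ez(B),\ E(v)=E(u_t)\Big\}.
$$
By \eqref{quasi} applied to $2v$, the functions $e^{-v}$ in question are bounded in $L^2(B)$. In particular $I<\infty$. By (a) the functions $U[e^{-v}]$ are uniformly bounded. They lie below $U[1]=|z|^2-1$, so their energies $\int_B(-U[e^{-v}])e^{-v}dV$ stay in a compact subset of $(0,\infty)$. The same is then true of the constants $c$ in the definition of $\hat v$, and the functions $\hat v$ are uniformly bounded.

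By Lemma \ref{improve}, there is therefore a uniformly bounded maximizing sequence $(v_j)$, and it satisfies $\|\hat v_j-v_j\|_{L^2}\to0$. Write $\hat v_j=c_jU[e^{-v_j}]$. Bounded families of psh functions are precompact in $L^2(B)$. Along a subsequence, $v_j\to v$ in $L^2(B)$ and $c_j\to c>0$. By (a), $\hat v_j\to v_*:=c\,U[e^{-v}]$ uniformly, and so $v_*=v$ almost everywhere. Thus $v_*$ solves \eqref{pb} with $\lambda=c^n$. Moreover
$$
\int_Be^{-v_*}\,dV=I,\qquad E(v_*)=\lim_{j\to\infty}c_j^n\int_B(-\hat v_j)e^{-v_j}\,dV=E(u_t).
$$
Theorem \ref{main} and \eqref{values} give $v_*=u_t$ and $I=1/(1-t)$.

Now let $u$ and $t$ be as in the statement, so that $E(\hat u)=E(u_t)$. By Lemma \ref{improve},
$$
\int_\Omega(e^{-u}-1)\,dV\leq\int_B(e^{-\hat u}-1)\,dV\leq I-1=\frac t{1-t}\,.
$$
If $\Omega=B$ and equality holds, then $\hat u=u$. So $u$ solves \eqref{pb} for some $\lambda$, and $u=u_t$ by Theorem \ref{main} and \eqref{deft}. Finally, \eqref{micro} implies
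$$
\log\int_\Omega e^{-u}\,dV\leq\log\frac1{1-t}=\frac{E(u)}{(n+1)^{n+1}}+\sum_{k=1}^n\frac{t^k}{k}\,,
$$
with equality for $u_t$. This proves \eqref{MT}, and letting $t\to1$ shows that its constants are optimal.
\end{proof}

To prove Theorem \ref{moser} we apply \eqref{MT} to a reparametrization of $u$, in the spirit of Maz'ya's level set method. The right reparametrization is not psh, so we take its envelope. The energy of the envelope is estimated as in the differentiability theorem of Berman and Boucksom \cite{BBo}.

\begin{lemma}\label{levels}
Let $\Omega\subset B$ be hyperconvex, $u\in\Ez(\Omega)\cap C(\overline\Omega)$ and $M(s)=\int_{\{u<-s\}}(dd^cu)^n$. For $0<s<\|u\|_\infty$,
$$
V(\{u\leq-s\})\leq e^{\gamma_n}e^{-n\tau(s)},\qquad\text{where }\ \tau(s)=\int_0^sM(\sigma)^{-1/n}\,d\sigma .
$$
\end{lemma}

\begin{proof}
The function $M$ is nonincreasing, and it is positive on $[0,s]$ by the comparison principle. Take a partition $0=s_0<\dots<s_k=s$ and define
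$$
b_i=\min\{0,\max(u,-s_i)+s_{i-1}\},\qquad\kappa_i=M(s_{i-1})^{-1/n},\qquad F_i=\sum_{l\leq i}\kappa_lb_l,\qquad F_0=0 .
$$
On the open set $D_i=\{u<-s_{i-1}\}$ the function $F_{i-1}$ is constant and $b_i$ is psh. Outside $D_i$ we have $b_i=0$. For $s_{i-1}<\sigma<s_i$, Stokes' theorem shows that $(dd^cb_i)^n$ has mass $M(\sigma)$ on $\{u<-\sigma\}$. Hence
$$
e_i:=\int_{D_i}(-b_i)(dd^cb_i)^n=\int_{s_{i-1}}^{s_i}M(\sigma)\,d\sigma\leq M(s_{i-1})(s_i-s_{i-1}).
$$

Fix $i$ and put $v_\kappa=\Pi(F_{i-1}+\kappa b_i)$ for $\kappa\geq0$. This function lies between a multiple of $u$ and $0$, so it belongs to $\Ez(\Omega)$ by (c). Let $\kappa<\kappa'$. By (b) and Young's inequality,
$$
E(v_{\kappa'})-E(v_\kappa)\leq(n+1)\int_\Omega(v_\kappa-v_{\kappa'})(dd^cv_{\kappa'})^n .
$$
By (d), the measure $(dd^cv_{\kappa'})^n$ is carried by the set where $v_{\kappa'}=F_{i-1}+\kappa'b_i$, and on this set $v_\kappa-v_{\kappa'}\leq(\kappa'-\kappa)(-b_i)$. Again by (d), $(dd^cv_{\kappa'})^n\leq(\kappa')^n(dd^cb_i)^n$ in $D_i$. Therefore
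$$
E(v_{\kappa'})-E(v_\kappa)\leq(n+1)(\kappa'-\kappa)(\kappa')^ne_i .
$$
Summing over finer and finer subdivisions of $[0,\kappa_i]$ we get $E(\Pi(F_i))\leq E(\Pi(F_{i-1}))+\kappa_i^{n+1}e_i$.

Let $v=\Pi(F_k)$ and $\tau'=\sum_i\kappa_i(s_i-s_{i-1})$. We have shown that $E(v)\leq\tau'$, and $v\leq F_k=-\tau'$ on $\{u\leq-s\}$. Inequality \eqref{MT} for $(n+1)v$ gives
$$
\log V(\{u\leq-s\})+(n+1)\tau'\leq\tau'+\gamma_n .
$$
As the mesh of the partition tends to zero, $\tau'$ tends to $\tau(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moser}]
By (c) and monotone convergence we may assume that $u$ is continuous on $\overline\Omega$ and $u\not\equiv0$.

In case (ii) we have $M\leq m^n$, so $\tau(s)\geq s/m$, and Lemma \ref{levels} gives the volume estimate. The second inequality follows from
$$
\int_\Omega(e^{-nu}-1)\,dV=n\int_0^\infty e^{ns}\,V(\{u<-s\})\,ds .
$$

In case (i), put $q=(n+1)/n$. Let $\phi$ be the inverse function of $\tau$, extended by the constant $\|u\|_\infty$ beyond the range of $\tau$. It is bounded, nondecreasing and Lipschitz, with $\phi(0)=0$ and
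$$
\int_0^\infty(\phi')^{n+1}\,d\tau=\int_0^\infty M(s)\,ds=E(u)\leq1 .
$$
By Lemma \ref{levels} and an integration by parts,
$$
\int_\Omega\big(e^{n|u|^q}-1\big)\,dV\leq e^{\gamma_n}\int_0^\infty e^{-n\tau}\,d\big(e^{n\phi(\tau)^q}\big)\leq e^{\gamma_n}\int_0^\infty e^{\chi(x)^q-x}\,dx ,
$$
where $\chi(x)=n^{1/q}\phi(x/n)$. The function $\chi$ is nondecreasing, $\chi(0)=0$ and $\int_0^\infty(\chi')^{n+1}dx\leq1$. Moser's one-dimensional lemma \cite{Mo} states that, under these conditions, the last integral is bounded by a constant depending only on $n$.
\end{proof}

\appendix

\section{About the regularity of bounded solutions}\label{app}

The right-hand side of \eqref{pb} decreases in $u$, so no comparison principle identifies a weak solution with a smooth one. On compact K\"ahler manifolds this difficulty was overcome by Sz\'ekelyhidi and Tosatti \cite{ST} with a parabolic flow. We use an iteration instead, together with the estimates of \cite{CKNS} in a quantitative form.

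\begin{proposition}\label{reg}
Let $u$ be as in Theorem \ref{main}. Then $u\in C^\infty(\overline B)$ and $u$ is strictly psh on $\overline B$.
\end{proposition}

\begin{proof}
Set $T\varphi=U[\lambda e^{-\varphi}]$. By comparison $u=Tu$, so $u$ is continuous on $\overline B$. Let
$$
\mathcal A=\{\varphi\in C^\infty(\overline B):\|\varphi\|_\infty\leq\|u\|_\infty+1\},\qquad N(\varphi)=1+\|D\varphi\|_\infty^4+\|\Delta\varphi\|_\infty ,
$$
where $D$ and $\Delta$ are Euclidean. Constants depend only on $n$, $\lambda$ and $\|u\|_\infty$.

\emph{Step 1: estimates for $T$.} Let $\varphi\in\mathcal A$ and $v=T\varphi$, which is smooth by (a). Put $L=v^{i\bar j}\partial_i\partial_{\bar j}$ and $\psi=Rv|_S$. We have $C^{-1}\leq\det(v_{i\bar j})\leq C$. Comparison with multiples of $|z|^2-1$ gives $\|v\|_\infty\leq C$ and $C^{-1}\leq\psi\leq C$. Since $\Delta v\geq0$, integration by parts yields
\begin{equation}\label{low}
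\|\Delta v\|_{L^1}+\|Dv\|_{L^2}\leq C .
\end{equation}

We differentiate $\log\det(v_{i\bar j})=\log\lambda-\varphi$ and use the concavity of $\log\det$. For a constant real direction $e$, and for the generator $X$ of a one-parameter subgroup of the unitary group,
$$
L(\partial_ev)=-\partial_e\varphi,\qquad L(Xv)=-X\varphi,\qquad L(\Delta v)\geq-\Delta\varphi .
$$
We have $Xv=0$ on $S$ and $L|z|^2\geq n\det(v_{i\bar j})^{-1/n}\geq C^{-1}$. For generators of unit size, the maximum principle gives $|Xv|\leq C\|D\varphi\|_\infty(1-|z|^2)$. These fields span the tangent spaces of $S$ and commute with the radial field. Hence the gradient of $\psi$ on $S$ is bounded by $C\|D\varphi\|_\infty$.

Formulas \eqref{bd1} hold for $v$ as well. If $W_1,\dots,W_{n-1}$ is a horizontal orthonormal frame, they give
$$
\det(v_{i\bar j})=\psi^{n-1}\Big(v_{i\bar j}z_i\bar z_j-\psi^{-1}\sum_l|W_l\psi|^2\Big)\quad\text{on }S .
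$$
Thus $\Delta v\leq C(1+\|D\varphi\|_\infty^2)$ on $S$.

As an operator on $\mathbb R^{2n}$, $L$ has coefficient determinant $4^{-2n}\det(v_{i\bar j})^{-2}\geq C^{-1}$. Alexandrov's maximum principle \cite[Theorem 9.1]{GT} therefore gives $\sup_Bh\leq\sup_Sh^++C\|f\|_{L^{2n}}$ whenever $Lh\geq f$. We obtain
$$
\|Dv\|_\infty\leq C\big(1+\|D\varphi\|_{L^{2n}}\big),\qquad\|\Delta v\|_\infty\leq C\big(1+\|D\varphi\|_\infty^2+\|\Delta\varphi\|_{L^{2n}}\big).
$$
So $N(T\varphi)\leq CN(\varphi)$ for all $\varphi\in\mathcal A$. If in addition $\varphi\in T(\mathcal A)$, then $\varphi$ satisfies \eqref{low}, and interpolation improves this to
\begin{equation}\label{gain}
N(T\varphi)\leq CN(\varphi)^\theta,\qquad\theta=1-\frac1{2n}\,.
\end{equation}

\emph{Step 2: iteration.} If $\delta=\|\varphi-u\|_\infty\leq1$, comparison gives $e^{\delta/n}u\leq T\varphi\leq e^{-\delta/n}u$. Hence, for a constant $\Lambda\geq1$,
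\begin{equation}\label{lip}
\|T\varphi-u\|_\infty\leq\Lambda\|\varphi-u\|_\infty .
\end{equation}
Approximating $u$ uniformly by elements of $\mathcal A$, we see from \eqref{lip} and \eqref{low} that $u\in H_0^1(B)$ with $\|Du\|_{L^2}\leq C$.

Extend $u$ by zero and let $\varphi_\varepsilon\in\mathcal A$ be its mollification at scale $\varepsilon$. Then $\|\varphi_\varepsilon-u\|_{L^2}\leq C\varepsilon$ and $N(\varphi_\varepsilon)\leq C\varepsilon^{-4}$. Put $v_j=T^j\varphi_\varepsilon$. By (a) and Step 1,
$$
\|v_1-u\|_\infty\leq C\varepsilon^{1/n},\qquad N(v_1)\leq C\varepsilon^{-4}.
$$
Let $k=k(\varepsilon)$ be the least positive integer with $\theta^{k-1}\log(1/\varepsilon)\leq1$. Then $\Lambda^k$ grows at most like a power of $\log(1/\varepsilon)$, so $\Lambda^k\varepsilon^{1/n}\to0$ as $\varepsilon\to0$. For small $\varepsilon$, \eqref{lip} shows inductively that $v_1,\dots,v_{k+1}\in\mathcal A$ and $\|v_{k+1}-u\|_\infty\leq C\Lambda^k\varepsilon^{1/n}$. By \eqref{gain},
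$$
\log N(v_k)\leq\theta^{k-1}\log N(v_1)+C\leq C,\qquad N(v_{k+1})\leq C .
$$

\emph{Step 3: conclusion.} The function $v=v_{k+1}$ has bounded Laplacian, and its Monge--Amp\`ere density is bounded from below. So the eigenvalues of $(v_{i\bar j})$ lie in $[C^{-1},C]$. As in \cite{Wa}, we view $v$ as a solution of a uniformly elliptic Bellman equation:
$$
\min_G\ \frac1n\,G^{i\bar j}v_{i\bar j}=\lambda^{1/n}e^{-v_k/n}\quad\text{in }B,\qquad v=0\quad\text{on }S .
$$
Here $G$ ranges over the Hermitian matrices of determinant one with eigenvalues in a fixed compact subset of $(0,\infty)$. The right-hand side is Lipschitz, uniformly in $\varepsilon$.

For such equations Safonov's global estimate \cite{Sa} provides $\beta\in(0,1)$, depending only on the dimension and the ellipticity constants, such that $\|v\|_{C^{2,\beta}(\overline B)}$ is controlled by $\|v\|_\infty$ and the $C^\beta$ norm of the right-hand side. Letting $\varepsilon\to0$ we find that $u\in C^{2,\beta}(\overline B)$, with $(u_{i\bar j})\geq C^{-1}\mathrm{Id}$. Schauder theory then gives $u\in C^\infty(\overline B)$.
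\end{proof}

\begin{thebibliography}{99}

\bibitem{ACKPZ} P. \AA hag, U. Cegrell, S. Ko\l odziej, H. H. Pham, A. Zeriahi, \emph{Partial pluricomplex energy and integrability exponents of plurisubharmonic functions}, Adv. Math. 222 (2009).

\bibitem{BT} E. Bedford, B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).

\bibitem{BB1} R. J. Berman, B. Berndtsson, \emph{Moser--Trudinger type inequalities for complex Monge--Amp\`ere operators and Aubin's ``hypoth\`ese fondamentale''}, Ann. Fac. Sci. Toulouse Math. 31 (2022); arXiv:1109.1263.

\bibitem{BB2} R. J. Berman, B. Berndtsson, \emph{Symmetrization of plurisubharmonic and convex functions}, Indiana Univ. Math. J. 63 (2014).

\bibitem{BBo} R. J. Berman, S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. 181 (2010).

\bibitem{Bl} Z. B\l ocki, \emph{The complex Monge--Amp\`ere operator in hyperconvex domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 23 (1996).

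\bibitem{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations. II}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{Ce1} U. Cegrell, \emph{Pluricomplex energy}, Acta Math. 180 (1998).

\bibitem{Ce2} U. Cegrell, \emph{The general definition of the complex Monge--Amp\`ere operator}, Ann. Inst. Fourier 54 (2004).

\bibitem{Ce3} U. Cegrell, \emph{Measures of finite pluricomplex energy}, Ann. Polon. Math. 123 (2019).

\bibitem{CP} U. Cegrell, L. Persson, \emph{The Dirichlet problem for the complex Monge--Amp\`ere operator: stability in $L^2$}, Michigan Math. J. 39 (1992).

\bibitem{CFP} G. Ciraolo, A. Farina, C. C. Polvara, \emph{Classification results, rigidity theorems and semilinear PDEs on Riemannian manifolds: a $P$-function approach}, arXiv:2406.13699.

\bibitem{FR} A. Farina, A. Roncoroni, \emph{Serrin's type problems in warped product manifolds}, Commun. Contemp. Math. 24 (2022).

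\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979).

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{GKY} V. Guedj, B. Kolev, N. Yeganefar, \emph{K\"ahler--Einstein fillings}, J. Lond. Math. Soc. 88 (2013).

\bibitem{GZ} V. Guedj, A. Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem{CL} C. Li, \emph{A Poho\v zaev identity and critical exponents of some complex Hessian equations}, J. Partial Differ. Equ. 29 (2016).

\bibitem{SYL} S.-Y. Li, \emph{Characterization for balls by potential function of K\"ahler--Einstein metrics for domains in $\C^n$}, Comm. Anal. Geom. 13 (2005).

\bibitem{LP} C. H. Lu, T.-T. Phung, \emph{On uniqueness of solutions to complex Monge--Amp\`ere mean field equations}, preprint (2025).

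\bibitem{Mo} J. Moser, \emph{A sharp form of an inequality by N. Trudinger}, Indiana Univ. Math. J. 20 (1971).

\bibitem{Ob} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971).

\bibitem{Pe} L. Persson, \emph{A Dirichlet principle for the complex Monge--Amp\`ere operator}, Ark. Mat. 37 (1999).

\bibitem{Sa} M. V. Safonov, \emph{On the classical solution of nonlinear elliptic equations of second order}, Math. USSR-Izv. 33 (1989).

\bibitem{ST} G. Sz\'ekelyhidi, V. Tosatti, \emph{Regularity of weak solutions of a complex Monge--Amp\`ere equation}, Anal. PDE 4 (2011).

\bibitem{WWZ} J. Wang, X.-J. Wang, B. Zhou, \emph{Moser--Trudinger inequality for the complex Monge--Amp\`ere equation}, J. Funct. Anal. 279 (2020).

\bibitem{Wa} Y. Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations}, Math. Res. Lett. 19 (2012).

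\bibitem{We} H. F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational Mech. Anal. 43 (1971).

\end{thebibliography}

\end{document}
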